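\documentclass[12pt]{article}

\usepackage{algpseudocode}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\sd}{\mathbin{\triangle}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Finding blocks of imprimitivity\\
in arbitrary transitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Let $G$ be a transitive permutation group of degree $n$, generated by
  a list $S$. We give a Las Vegas algorithm which finds a block system
  for $G$, or proves that $G$ is primitive, in expected time
  $O(n\log^3 n+n|S|\log n)$. We also give a deterministic algorithm
  which does this in time $n^{5/3}|S|\log^{O(1)}n$.

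  Both algorithms apply to every transitive group, and neither depends on
  the Classification of Finite Simple Groups. The best previous
  bound in this generality was Atkinson's $O(n^2|S|)$, from 1975.
  Beals recently gave a deterministic nearly linear time algorithm for
  groups with a small-base action on points or on blocks, and a
  sub-quadratic one which leaves out three families of actions.

  The main new tool is a procedure which constructs expanding generators
  for an action of degree $N$ in $O(\log^3N+|S|\log N)$ group
  operations, however large the group may be.
\end{abstract}

\section{Introduction}
\subsection{Background}
Suppose that $G=\langle S\rangle\leq\Sym(\Omega)$ is transitive,
where $|\Omega|=n\geq2$. A nonempty set $\Delta\subseteq\Omega$ is a
{\em block}\/ if each image $\Delta^g$ is equal to $\Delta$ or disjoint
from it. When $1<|\Delta|<n$, these images form a {\em block system}\/,
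and $G$ is {\em primitive}\/ if it has no block system. The
{\em block problem}\/ is to produce a block system or else report,
correctly, that $G$ is primitive.

We use the unit-cost model, in which two permutations are multiplied
in time $O(n)$. Logarithms are binary, and $\tO$ hides a fixed power of
$\log n$. The input has length $n|S|$, and a time of $\tO(n|S|)$ is
called {\em nearly linear}\/.

Atkinson~\cite{Atkinson} solved the block problem in time $O(n^2|S|)$.
Beals~\cite{Beals93} and then Sch\"onert and Seress~\cite{SS} obtained
$O(n\log^3|G|+n|S|\log|G|)$. This is nearly linear for
{\em small-base}\/ groups, those with $\log|G|$ bounded by a power of
$\log n$.

The closest work to ours is the recent paper of Beals~\cite{Beals25}.
Its main theorem gives a deterministic algorithm, running in time
$O(n\log^5n+n|S|\log^2n)$, which solves the block problem unless all
primitive actions of $G$ on points or on block systems are
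{\em large}\/. An action is large if its socle is $\Alt(m)^d$, permuting
$d$-tuples of $k$-subsets of an $m$-set. The proof uses a theorem of
Kelsey and Roney-Dougal~\cite{KRD}, and through it the Classification
of Finite Simple Groups. Given time $O(n^{5/3}\log^3n+n^{4/3}|S|\log n)$,
Beals reduces the exceptions to the three families with $kd\leq2$,
and he leaves open whether Atkinson's bound can be improved for these.
The exceptions include $\Sym(n)$ and $\Sym(2)\wr\Sym(n/2)$.

Here we remove the exceptions from both of these results. For the
first we use randomness, and we also reduce the running time.
For the second our algorithm is deterministic.

\subsection{Suborbits and random elements}
Fix $\alpha\in\Omega$. The orbits of the stabilizer $G_\alpha$ are the
{\em suborbits}\/ of $G$. A {\em transversal of depth $D$}\/ consists of
elements $r_\gamma\in G$, for $\gamma\in\Omega$, with
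$\alpha^{r_\gamma}=\gamma$ and $r_\alpha=1$, each written as a word of
length at most $D$ in stored permutations. We always store a
permutation together with its inverse, so $r_\gamma^{\pm1}$ can be
applied to a point in time $O(D)$.

Given the suborbits and a transversal of small depth, the method of
Sch\"onert and Seress solves the block problem in nearly linear time.
Both are easy to obtain from uniformly random elements of $G$. Such
elements are also the basis of fast tests for $\Alt(n)$ and $\Sym(n)$,
such as Unger's~\cite{Unger}. The difficulty is to produce them.
The proven bounds for random
generation~\cite{Babai91,Cooperman,Dixon,MM} call for at least on the
order of $\log|G|$ group operations, and for $\Sym(n)$ this already
takes more than quadratic time.

We need much less than uniformity on $G$. It is enough that the image
of each ordered pair of points be nearly uniform on its orbit, and the
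action on pairs has degree only $n^2$. We show that the cost of such
elements is governed by the degree of the action.

\begin{theorem}\label{expander}
  Given generators $S$ of a finite group $G$ and an integer $N\geq2$,
  a randomized algorithm constructs a list $T$ of $O(\log N)$ elements
  of $G$, closed under inverses, using $O(\log^3N+|S|\log N)$
  multiplications and inversions. For each fixed action of $G$ on at
  most $N$ points, the following holds with probability at least
  $1-1/N$: on every orbit, all eigenvalues of the random walk defined by
  $T$, apart from one eigenvalue $1$, lie in $[-1/2,1/2]$.
\end{theorem}

The algorithm never looks at the action. We can therefore apply it to
$\Omega\times\Omega$ while multiplying only permutations of degree $n$.
This gives the suborbits with high probability
(Lemma~\ref{suborbits}), and leads to our main result.

\begin{theorem}\label{main}
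  A Las Vegas algorithm solves the block problem for every transitive
  group $G=\langle S\rangle$ of degree $n$ in expected time
  $$O(n\log^3n+n|S|\log n).$$
  Its answer is always correct, and it finishes within this bound with
  probability at least $1-1/n$.
\end{theorem}

The probability is over the choices of the algorithm alone; the
generators are arbitrary. We have not tried to optimize the implied
constants, which are very large.

\subsection{Deterministic algorithms}
Without randomness, even the transversal is an obstacle. The
construction of Babai, Cooperman, Finkelstein and Seress~\cite{BCFS}
has a depth bound of $2\log|G|$, which is of no use for $\Sym(n)$.
We construct a transversal of depth $O(\log^2n)$ by a chip-firing
argument. We then show how a single large suborbit can be used to
merge many candidates for the second point of a block.

\begin{theorem}\label{deterministic}
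  A deterministic algorithm solves the block problem for every
  transitive group $G=\langle S\rangle$ of degree $n$ in time
  $\tO(n^{5/3}|S|)$.
\end{theorem}

We do not obtain an algorithm for all groups which is both deterministic
and nearly linear. On the groups that they cover, the deterministic
bounds of~\cite{Beals25} are not improved by
Theorem~\ref{deterministic}.

\subsection{Organization}
Section~\ref{amplification} presents the procedure behind
Theorem~\ref{expander} and proves that theorem.
Section~\ref{primitivity} gives the form of the Sch\"onert--Seress
algorithm that we need, and deduces Theorem~\ref{main}.
Section~\ref{subquadratic} proves Theorem~\ref{deterministic};
of the earlier results it uses only Lemma~\ref{step}.

\section{Amplification}\label{amplification}
\subsection{Random subproducts}
A {\em random subproduct}\/ of a list is the product, in order, of a
sublist in which each entry is kept independently with probability $1/2$.
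The two facts below go back to Babai, Cooperman, Finkelstein, Luks and
Seress~\cite{BCFLS}.

\begin{proposition}[\cite{BCFLS}]\label{subproduct}
  If $K$ is a proper subgroup of $\langle S\rangle$, then a random
  subproduct of $S$ lies outside $K$ with probability at least $1/2$.
\end{proposition}

\begin{proposition}\label{merge}
  Let $K$ act on at most $N$ points, and let $h$ be a random element of
  $K$, with any distribution. Suppose that $\Pr[A^h\neq A]\geq3/8$ for
  each nonempty proper subset $A$ of an orbit. Then $O(\log N)$
  independent copies of $h$ generate a group with the same orbits as
  $K$, with probability at least $1-N^{-3}$.
\end{proposition}
\begin{proof}
  Add the copies one at a time, and count those orbits of the group
  generated so far which are not $K$-orbits. Each one that the next
  copy fails to stabilize is merged with another. So each copy
  multiplies the expected count by at most $13/16$.
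\end{proof}

\subsection{Spreading lists}
Until Section~\ref{rounds}, let $G$ act transitively on a set $\Xi$ of
at most $N$ points, and let $S_0$ be a list of elements of $G$ which
generates a transitive subgroup. We let $G$ act on real functions on
$\Xi$ by $(gf)(\beta)=f(\beta^g)$. Norms and inner products are taken
with respect to counting measure. A nonempty list $T$ is
{\em symmetric}\/ if each element occurs in it as often as its inverse.
Then $P_T=|T|^{-1}\sum_{t\in T}t$ is a symmetric stochastic matrix.
We fix the constants
$$\epsilon=10^{-6},\qquad \ell=4800.$$

\begin{definition}
  Let $\kappa>0$. A symmetric list $T$ is
  {\em $\kappa$-spreading}\/ on $\Xi$ if every function $f$ satisfies
  $$\|P_Tf\|_2\leq\epsilon\|f\|_2+\|f\|_1/\sqrt\kappa.$$
\end{definition}

For $\kappa\leq1$ this holds for every symmetric list. If $T$ is
$\kappa$-spreading and $t$ is uniform in $T$, then the Cauchy--Schwarz
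inequality gives, for $U,W\subseteq\Xi$,
\begin{equation}\label{collision}
  \E|U^t\cap W|=\langle1_U,P_T1_W\rangle
  \leq\sqrt{|U||W|}\,\Bigl(\epsilon+\sqrt{|W|/\kappa}\Bigr).
\end{equation}
So $t$ usually makes two sets nearly disjoint, provided that they are
small compared with $\kappa$.

Our aim is to double $\kappa$. The obstruction is a set $A$ which is
almost invariant under $T$. We define the {\em boundary}\/ of $A$ under
$g$, and its size, by
$$\partial_A(g)=A^g\sd A,\qquad \psi_A(g)=|\partial_A(g)|.$$
Then $\psi_A(g)=\|1_A-g1_A\|_2^2$ is an even integer, and
$\psi_A(g^{-1})=\psi_A(g)$. Moreover
\begin{equation}\label{cocycle}
  \partial_A(gh)=\partial_A(g)^h\sd\partial_A(h),
\end{equation}
so $\psi_A(gh)\leq\psi_A(g)+\psi_A(h)$.

Although $A$ may be too large for (\ref{collision}) to be useful, its
boundaries are small. If we insert a random element of $T$ between two
factors, their boundaries should add with little cancellation.
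Repeating this in a Fibonacci recurrence should make the boundary grow
exponentially, until it has size on the order of $\kappa$. No knowledge
of $A$ is needed. Figure~\ref{amplify} gives the procedure, in which all
random choices are uniform and independent unless stated otherwise.
The recurrence resembles product replacement~\cite{CLMNO} and
Cooperman's Fibonacci cube~\cite{Cooperman}.

\begin{figure}[ht]
\begin{algorithmic}
\Procedure{Amplify}{$S_0,T$}
  \State $m\gets|T|+1+\lceil7\log(12N)\rceil$
  \State $g_0\gets$ a random subproduct of $S_0$
  \State $g_1\gets$ a product of $\ell$ random elements of $T$
  \For{$j=1,\ldots,m-1$}
    \State $t_j\gets$ a random element of $T$
    \State $g_{j+1}\gets g_{j-1}t_jg_j$
  \EndFor
  \State $h\gets1$
  \For{$i=0,\ldots,m$}
    \State Choose a random $j\in\{0,\ldots,m\}$ and a random sign
    \State With probability $1/2$, set $h\gets hg_j^{\pm1}$
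  \EndFor
  \State {\bf return} $h$
\EndProcedure
\end{algorithmic}
\caption{The amplification procedure}\label{amplify}
\end{figure}

\begin{lemma}\label{amplification lemma}
  There is an absolute constant $c\in(0,1)$ with the following property.
  If $T$ is $\kappa$-spreading, then the output $h$ of {\sc Amplify}
  satisfies
  $$\E\,\psi_A(h)\geq c\min(|A|,\kappa)$$
  for all $A\subseteq\Xi$ with $|A|\leq|\Xi|/2$. Also, the matrix $\E h$
  is symmetric and positive semidefinite.
\end{lemma}

\subsection{Growth of the boundary}
We now prove Lemma~\ref{amplification lemma}. Let $T$ be
$\kappa$-spreading and write $P=P_T$. Say that a step from $\beta$ to
$\beta^t$ {\em crosses}\/ $A$ if exactly one of its ends is in $A$. Let
$q_A(\beta)$ be the probability of this for a random $t\in T$, and put
$$e(A)=\sum_\beta q_A(\beta)=\E\,\psi_A(t).$$

The elements $t_j$ have boundaries of their own, of average size $e(A)$,
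and these could cancel the growth. So the recurrence must first reach a
level well above $e(A)$. We show that it does so when $A$ is
{\em smooth}\/, meaning that $q_A(\beta)\leq2/3$ for all $\beta$.
In the next two lemmas we drop $A$ from the notation.

\begin{lemma}\label{start}
  If $A$ is smooth and $e\leq\epsilon^2\kappa$, then
  $\E\,\psi(g_1)\geq\ell e/4$.
\end{lemma}
\begin{proof}
  We have $\|q\|_2^2\leq\|q\|_1=e$. So for all $i\geq1$,
  \begin{equation}\label{lag}
    \langle q,P^iq\rangle\leq\|q\|_2\|Pq\|_2
    \leq\sqrt e\,(\epsilon\sqrt e+e/\sqrt\kappa)\leq2\epsilon e.
  \end{equation}
  Expanding $(2-3q(\beta))(2-3q(\beta^t))\geq0$ gives
  $$q(\beta)+q(\beta^t)\leq\tfrac23+\tfrac32q(\beta)q(\beta^t).$$
  Sum this over the crossing steps $(\beta,t)$ and divide by $|T|$.
  Since $T$ is symmetric, we get
  $2\|q\|_2^2\leq\frac23e+\frac32\langle q,Pq\rangle$. Hence
  \begin{equation}\label{adjacent}
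    \|q\|_2^2\leq(\tfrac13+\tfrac32\epsilon)e.
  \end{equation}

  The $\ell$ factors of $g_1$ define a walk from each point of $\Xi$,
  and $\psi(g_1)$ is the number of these walks which cross an odd number
  of times. The expected number of walks crossing at step $i$ is $e$.
  For $i<j$, the expected number crossing at both steps $i$ and $j$ is
  $\langle q,P^{j-i-1}q\rangle$, as we see by summing over the position
  after step $i$. For an integer $z\geq0$, the indicator that $z$ is odd
  is at least $z-2\binom z2$. By (\ref{lag}) and (\ref{adjacent}),
  $$\E\,\psi(g_1)\geq\ell e-2\ell(\tfrac13+\tfrac32\epsilon)e
    -2\ell^2\epsilon e\geq\ell e/4.\qedhere$$
\end{proof}

\begin{lemma}\label{fibonacci}
  Suppose that $A$ is smooth, that $A\neq\emptyset,\Xi$, and that
  $e\leq\epsilon^2\kappa$. Then
  $\max_j\psi(g_j)\geq\frac23\epsilon^2\kappa$ with probability at least
  $1/57600$.
\end{lemma}
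\begin{proof}
  Put $\psi_j=\psi(g_j)$, and for $j\geq1$ consider the integers
  $$x_j=\psi_j+\tfrac12\psi_{j-1}.$$
  It suffices to reach $x_j\geq\epsilon^2\kappa$. Let $b=\max(300e,1/2)$.

  We first claim that, with probability at least $1/14400$, some
  $j\leq|T|+1$ has $x_j\geq2b$. If $e=0$, then by
  Proposition~\ref{subproduct} we have $A^{g_0}\neq A$, and so
  $x_1\geq1$, with probability at least $1/2$. If $e>0$, then by
  integrality it is enough to have $x_j\geq600e$. There are two cases.
  \begin{itemize}
  \item Some $t\in T$ has $\psi(t)\geq1800e$. With probability at least
    $1/2$ this $t$ is chosen as $t_j$ for some $j\leq|T|$. The recurrence
    gives
    $$\psi(t_j)\leq\psi_{j-1}+\psi_j+\psi_{j+1}\leq2x_j+x_{j+1},$$
    so one of $x_j,x_{j+1}$ is then at least $600e$.
  \item There is no such $t$. Then $\psi_1\leq1800\ell e$ always. By
    Lemma~\ref{start}, we have $\psi_1\geq\ell e/8=600e$ with probability
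    at least $1/14400$.
  \end{itemize}
  This proves the claim.

  Next we analyze one step. Condition on the choices made before $t_j$,
  and suppose that $x=x_j$ satisfies $b\leq x<\epsilon^2\kappa$. Let
  $U=\partial(g_{j-1})$ and $W=\partial(g_j)^{g_j^{-1}}$.
  By (\ref{cocycle}),
  \begin{equation}\label{growth}
    \psi_{j+1}=|U^{t_j}\sd\partial(t_j)\sd W|
    \geq\psi_{j-1}+\psi_j-2|U^{t_j}\cap W|-\psi(t_j).
  \end{equation}
  As $|U|\leq2x$ and $|W|\leq x$, (\ref{collision}) gives
  $\E|U^{t_j}\cap W|\leq3\epsilon x$. Let $E_1$ be the event
  $\psi(t_j)>x/10$, and $E_2$ the event $|U^{t_j}\cap W|>x/10$.
  By Markov's inequality,
  $$\Pr[E_1]\leq b/(30x),\qquad\Pr[E_2]\leq30\epsilon.$$
  If neither event occurs, then (\ref{growth}) gives
  $$x_{j+1}\geq\psi_{j-1}+\tfrac32\psi_j-\tfrac3{10}x\geq\tfrac65x.$$
  If only $E_2$ occurs, the loss is bounded. Indeed
  $g_{j-1}=g_{j+1}g_j^{-1}t_j^{-1}$, so
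  $\psi_{j-1}\leq\psi_{j+1}+\psi_j+\psi(t_j)$. This gives
  $x\leq3x_{j+1}+x/20$, and so $x_{j+1}\geq x/4$.

  Define $V_i=\min(1,b/x_i)$, with $V_i=1$ when $x_i=0$. Using
  $V_{j+1}\leq1$ on $E_1$, we obtain
  \begin{equation}\label{drift}
    \E V_{j+1}\leq(\tfrac56+120\epsilon+\tfrac1{30})V_j\leq0.9\,V_j.
  \end{equation}

  Now condition on the history up to the first $j\leq|T|+1$ with
  $x_j\geq2b$. From there, stop at the first index at which $x_j$ is
  outside $[b,\epsilon^2\kappa)$. By (\ref{drift}) the stopped sequence
  $V_j$ is a supermartingale, starting from at most $1/2$. So the
  probability of stopping with $x_j<b$ is at most $1/2$. Also
  $V_j\geq1/(3N)$ always, so the probability of not having stopped after
  $i$ further steps is at most $3N\cdot0.9^i$. For
  $i=\lceil7\log(12N)\rceil$ this is at most $1/4$. Therefore, with
  conditional probability at least $1/4$, some $j\leq m$ has
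  $x_j\geq\epsilon^2\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{amplification lemma}]
  We first bound $M=\E\max_j\psi_A(g_j)$ from below. Since
  $t_1=g_0^{-1}g_2g_1^{-1}$, we have $M\geq e(A)/3$. If
  $|A|\leq\kappa/16$, then (\ref{collision}) gives
  $\E|A^t\cap A|\leq|A|/2$, so $e(A)\geq|A|$ and $M\geq|A|/3$. If
  $e(A)\geq\epsilon^2\kappa/9$, then $M\geq\epsilon^2\kappa/27$.

  In the remaining case, $|A|>\kappa/16$ and $e(A)<\epsilon^2\kappa/9$.
  We modify $A$ as follows: while some point $\beta$ has $q(\beta)>2/3$
  for the current set, move $\beta$ to the other side. Each move lowers
  $e$ by at least $2q(\beta)-2(1-q(\beta))>2/3$. We therefore arrive at a
  smooth set $A'$ with
  $$e(A')\leq e(A),\qquad
    |A\sd A'|\leq\tfrac32e(A)<\epsilon^2\kappa/6.$$
  Both $A$ and its complement have more than $\kappa/16$ points, so
  $A'\neq\emptyset,\Xi$. Also $\psi_A\geq\psi_{A'}-\epsilon^2\kappa/3$.
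  Lemma~\ref{fibonacci}, applied to $A'$, gives
  $M\geq\epsilon^2\kappa/172800$. Thus in all cases $M$ is at least a
  constant multiple of $\min(|A|,\kappa)$.

  It remains to show that $\E\,\psi_A(h)\geq M/8$. Condition on
  $g_0,\ldots,g_m$, and put $y=m+1$. The conditional mean of $h$ is $R^y$,
  where
  $$I-R=\frac1{4y}\sum_{j=0}^m(2I-g_j-g_j^{-1}).$$
  The matrix $R$ is symmetric with spectrum in $[0,1]$, which proves the
  assertion about $\E h$. For every $j$ and $f$ we have
  $\|f-g_jf\|_2^2\leq4y\langle f,(I-R)f\rangle$. Write $v=1_A$ as $v'+v''$,
  where $v'$ is the projection of $v$ on the eigenspaces of $I-R$ with
  eigenvalue at most $1/y$. For $\lambda\in[0,1]$ we have
  $\min(1,y\lambda)\leq2(1-(1-\lambda)^y)$. Hence, for every $j$,
  \begin{align*}
    \psi_A(g_j)&\leq2\|v'-g_jv'\|_2^2+2\|v''-g_jv''\|_2^2\\
    &\leq8y\langle v',(I-R)v'\rangle+8\|v''\|_2^2\\
    &\leq16\langle v,(I-R^y)v\rangle\\
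    &=8\,\E[\psi_A(h)\mid g_0,\ldots,g_m].
  \end{align*}
  Take the maximum over $j$ and then the expectation.
\end{proof}

\subsection{Expanding generators}\label{rounds}
A product of boundedly many outputs of {\sc Amplify} spreads twice as
well as $T$ does. The proof is the standard passage from a Cheeger
inequality to a Nash inequality; see for example~\cite{GMT}.

\begin{lemma}\label{nash}
  There is an absolute constant $p$ such that, in the setting of
  Lemma~\ref{amplification lemma}, the matrix $Q=\E h$ satisfies
  $$\|Q^pf\|_2\leq\frac\epsilon2\|f\|_2
    +\frac{\|f\|_1}{\sqrt{\min(2\kappa,|\Xi|/4)}}$$
  for all $f$. If $\kappa\geq|\Xi|/8$ and $f$ has sum zero, then
  $\|Q^pf\|_2\leq\frac\epsilon2\|f\|_2$.
\end{lemma}
\begin{proof}
  Put $\kappa'=\min(4\kappa,|\Xi|/2)$ and
  $$\mathcal E(f)=\langle f,(I-Q)f\rangle=\tfrac12\E\|f-hf\|_2^2.$$
  Sets with $|A|\leq\kappa'$ satisfy $\E\,\psi_A(h)\geq c|A|/4$.
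  Let $u\geq0$ be supported on at most $\kappa'$ points. Integrating over
  the level sets of $u^2$, and then using Cauchy--Schwarz, we get
  $$\tfrac c4\|u\|_2^2\leq\E\|u^2-(hu)^2\|_1
    \leq2\|u\|_2\sqrt{2\mathcal E(u)}.$$
  So, with $\eta=c^2/128$,
  \begin{equation}\label{cheeger}
    \mathcal E(u)\geq\eta\|u\|_2^2.
  \end{equation}

  Given $f$, take $u=\max(|f|-\|f\|_1/\kappa',0)$. This function is
  supported on at most $\kappa'$ points. It satisfies
  $\mathcal E(u)\leq\mathcal E(f)$ and
  $\|u\|_2^2\geq\|f\|_2^2-2\|f\|_1^2/\kappa'$. As the spectrum of $Q$ is in
  $[0,1]$,
  $$\|Qf\|_2^2\leq\|f\|_2^2-\mathcal E(f)
    \leq(1-\eta)\|f\|_2^2+2\eta\|f\|_1^2/\kappa'.$$
  Since $\|Qf\|_1\leq\|f\|_1$, iteration gives
  $$\|Q^pf\|_2^2\leq(1-\eta)^p\|f\|_2^2+2\|f\|_1^2/\kappa'.$$
  Choosing $p$ with $(1-\eta)^p\leq\epsilon^2/4$ proves the first
  assertion.

  For the second, $\kappa'=|\Xi|/2$. Let $a$ be a median of $f$. Then
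  (\ref{cheeger}) applies to the positive and negative parts $u_\pm$ of
  $f-a$, and so
  $$\mathcal E(f)\geq\mathcal E(u_+)+\mathcal E(u_-)
    \geq\eta\|f-a\|_2^2\geq\eta\|f\|_2^2.$$
  Thus $Q$ has norm at most $1-\eta$ on functions of sum zero.
\end{proof}

Calling {\sc Amplify} recursively would multiply the cost at each
level. We instead replace the new distribution by a short list of
samples, in the manner of Alon and Roichman~\cite{AR}. A similar
alternation between improving expansion and reducing degree appears in
Reingold's connectivity algorithm~\cite{Reingold}. We use the following
case of the matrix Hoeffding inequality.

\begin{proposition}[{\cite[Theorem 1.3]{Tropp}}]\label{hoeffding}
  Let $X_1,\ldots,X_k$ be independent random symmetric matrices of
  order at most $N$, each of mean zero and operator norm at most $2$.
  The probability that their average has norm at least $\delta$ is at
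  most $2N\exp(-k\delta^2/32)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{expander}]
  Let $S_0$ consist of $O(\log N)$ random subproducts of $S$. By
  Propositions~\ref{subproduct} and~\ref{merge}, the group
  $\langle S_0\rangle$ has the same orbits as $G$, except with
  probability $N^{-3}$.

  Start with $T=(1)$ and perform $\lceil\log N\rceil+1$ rounds. In each
  round, form $k$ independent elements $w_1,\ldots,w_k$, each a product
  of $p$ independent outputs of {\sc Amplify}$(S_0,T)$. Then replace $T$
  by the list $T'$ of the $w_i$ and their inverses. Let $Q$ be the mean
  of an output of {\sc Amplify}, acting on all the orbits together.
  Apply Proposition~\ref{hoeffding} to $X_i=(w_i+w_i^{-1})/2-Q^p$.
  For a suitable $k=O(\log N)$, we have $\|P_{T'}-Q^p\|\leq\epsilon/2$
  except with probability $N^{-3}$.

  The total probability of an exception is at most
  $(\lceil\log N\rceil+2)N^{-3}\leq1/N$. Suppose that none occurs. By
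  induction and Lemma~\ref{nash}, after $i$ rounds $T$ is
  $\min(2^i,|\Xi|/4)$-spreading on each orbit $\Xi$. In the last round
  the second assertion of Lemma~\ref{nash} therefore applies. So the
  final $P_T$ has norm at most $\epsilon$ on the functions of sum zero
  on each orbit.

  Forming $S_0$ takes $O(|S|\log N)$ operations. There are $O(\log^2N)$
  calls to {\sc Amplify}, and each takes $O(\log N)$ operations.
\end{proof}

\section{Primitivity testing with amplification}\label{primitivity}
We return to a transitive group $G=\langle S\rangle\leq\Sym(\Omega)$.
For $\beta\neq\alpha$, let $B(\beta)$ be the smallest block containing
$\alpha$ and $\beta$. Thus $G$ is primitive exactly when every $B(\beta)$
is $\Omega$. Any one $B(\beta)$, together with its images, can be found
in time $O(n|S|\log n)$ by the algorithm of Atkinson, Hassan and
Thorne~\cite{AHT}.

A {\em Schreier forest}\/ for a subgroup $H$ consists of a spanning tree
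on each $H$-orbit, with each edge labeled by a stored element of $H$
that carries one end to the other.

The next lemma is essentially one pass of the algorithm of Sch\"onert
and Seress~\cite{SS}, \cite[Section 5.5]{Seress}. Their algorithm
constructs transversals for certain subgroups of $G$. We use a binary
search instead, so that the time does not depend on $|G|$.

\begin{lemma}\label{step}
  Suppose that we have a transversal of depth $D$ and a Schreier forest
  for a subgroup $H\leq G_\alpha$. In deterministic time
  $O(nD\log n+n|S|)$ we can either solve the block problem, or find an
  $h\in G_\alpha$ which fails to stabilize some $H$-orbit.
\end{lemma}
\begin{proof}
  We maintain a partition of $\Omega\setminus\{\alpha\}$ into classes.
  Each class $\Lambda$ is a union of $H$-orbits and has a root
  $\lambda\in\Lambda$ such that $B(\lambda)\subseteq B(\beta)$ for all
  $\beta\in\Lambda$. Initially the classes are the $H$-orbits, with
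  arbitrary roots.

  Take a smallest class $\Lambda$, with root $\lambda$, and let
  $K=\langle H,r_\lambda\rangle$. This group stabilizes $B(\lambda)$, so
  $\Delta=\alpha^K$ is contained in $B(\lambda)$. Enumerate $\Delta$ by
  applying $r_\lambda$ and adding whole $H$-orbits. If we meet a point of
  another class $\Lambda'$, then $B(\lambda)$ contains the root of
  $\Lambda'$. In that case we stop at once, merge $\Lambda$ into
  $\Lambda'$, keep the root of $\Lambda'$, and begin again with a
  smallest class. An enumeration costs $O(|\Lambda|D)$, and a merge at
  least doubles the class of each point of $\Lambda$. So after total time
  $O(nD\log n)$ some enumeration finishes, with
  $\Delta\subseteq\Lambda\cup\{\alpha\}$.

  If $\Delta=\Omega$, then there is just one class and
  $B(\lambda)=\Omega$, so $G$ is primitive. Otherwise $1<|\Delta|<n$,
  and we try to tile $\Omega$. Start with the tile $\Delta$, and
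  repeatedly add $\Delta^{r_\gamma}$ for an uncovered point $\gamma$,
  stopping if two tiles meet. If we obtain a partition, test whether $S$
  preserves it. This takes time $O(nD+n|S|)$. Either we have a block
  system, or we have an element $g=r_\gamma yr_{\gamma'}^{-1}$, with
  $y\in S\cup\{1\}$, such that $\Delta^g$ meets $\Delta$ but differs
  from it.

  In the latter case choose $\beta\in\Delta$ with $\beta^g\in\Delta$. If
  $r_\beta$ and $r_{\beta^g}$ both stabilize $\Delta$, put
  $h=r_\beta gr_{\beta^g}^{-1}$. If not, we have a point
  $\omega\in\Delta$ for which $r_\omega$ does not stabilize $\Delta$.
  Find a path from $\alpha$ to $\omega$ made of forest edges and steps
  by $r_\lambda$. Recall that $r_\alpha=1$. Binary search on the path
  finds, in time $O(nD\log n)$, consecutive points $\gamma$ and $\gamma^k$,
  with $k\in K$ known, such that $r_\gamma$ stabilizes $\Delta$ and
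  $r_{\gamma^k}$ does not. Put $h=r_\gamma kr_{\gamma^k}^{-1}$.

  In both cases $h$ fixes $\alpha$ and $\Delta^h\neq\Delta$. As $\Delta$
  is a union of $H$-orbits, $h$ is as required.
\end{proof}

If $H$ has the same orbits as $G_\alpha$, the second outcome is
impossible. Theorem~\ref{expander} supplies such an $H$.

\begin{lemma}\label{suborbits}
  In time $O(n\log^3n+n|S|\log n)$, a randomized algorithm either
  reports failure or returns a transversal of depth $O(\log n)$ and
  $O(\log n)$ generators of a subgroup $H\leq G_\alpha$. With probability
  at least $1-1/n$, it returns an $H$ whose orbits are the suborbits
  of $G$.
\end{lemma}
\begin{proof}
  Construct $T$ by Theorem~\ref{expander} with $N=n^2$, and put
  $L=\lceil2\log n\rceil+2$. Suppose that the conclusion of that theorem
  holds for the action on $\Omega\times\Omega$. Let $w$ be a product of
  $L$ random elements of $T$. For pairs $\xi,\xi'$ in the same orbit
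  $\Xi$,
  \begin{equation}\label{mixing}
    \Pr[\xi^w=\xi']\geq\frac1{|\Xi|}-2^{-L}\geq\frac3{4|\Xi|}.
  \end{equation}
  Taking $\Xi$ to be the diagonal, we see that breadth-first search from
  $\alpha$ using $T$ gives a transversal of depth $L$. The algorithm
  performs this search, and reports failure if it does not reach every
  point within $L$ steps.

  Now let $h=wr_{\alpha^w}^{-1}\in G_\alpha$. Let $\delta,\delta'$ belong
  to a suborbit $\Gamma$. The orbit of $(\alpha,\delta)$ has $n|\Gamma|$
  elements, and $\delta^h=\delta'$ whenever $(\alpha,\delta)^w$ is one of
  the $n$ pairs $(\alpha,\delta')^{r_\gamma}$. So (\ref{mixing}) gives
  $\Pr[\delta^h=\delta']\geq3/(4|\Gamma|)$. If $\Gamma$ is split into two
  nonempty parts, then $h$ carries a given point of the smaller part
  into the other with probability at least $3/8$. By
  Proposition~\ref{merge}, we can take $H$ to be generated by $O(\log n)$
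  independent copies of $h$. These cost $O(n\log^2n)$ to construct.
  The total probability of an exception is at most
  $n^{-2}+n^{-3}\leq1/n$.
\end{proof}

To solve the block problem, run the algorithm of Lemma~\ref{suborbits},
construct a Schreier forest for $H$, and apply Lemma~\ref{step}. If no
answer is obtained, start again. Lemma~\ref{step} is valid for every
$H\leq G_\alpha$, so any answer is correct. Each attempt takes time
$O(n\log^3n+n|S|\log n)$ and succeeds with probability at least
$1-1/n$. This proves Theorem~\ref{main}.

\section{Sub-quadratic time without randomness}\label{subquadratic}
All algorithms in this section are deterministic. We may assume that
$n\geq64$.

\subsection{A shallow transversal}
We begin with a deterministic version of random subproducts.

\begin{proposition}\label{few}
  In time $\tO(n|S|)$ we can find a symmetric list $Y$ of $O(\log n)$
  elements of $G$ which generates a transitive group.
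\end{proposition}
\begin{proof}
  Let $S=(s_1,s_2,\ldots)$, and suppose that the elements found so far
  generate an intransitive group. For each of its orbits $A$, let $i(A)$
  be the last $i$ with $A^{s_i}\neq A$. Start with $w=1$, and for
  $i=1,2,\ldots$ either keep $w$ or replace it by $ws_i$. An orbit with
  $i(A)=i$ is not stabilized by both candidates. Choose a candidate which
  fails to stabilize at least half of these orbits. Later factors
  stabilize them, and so cannot undo this. Adjoining the final $w$
  therefore reduces the number of orbits by at least a quarter, at a
  cost of $\tO(n|S|)$. Repeat until the group is transitive, and adjoin
  inverses.
\end{proof}

The next lemma moves many small sets off themselves with one
permutation. We build a word letter by letter, guided by a potential
taken from the chip-firing game~\cite{BLS}. The bound on the number of
firings follows an argument of Tardos~\cite{Tardos}.

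\begin{lemma}\label{chips}
  Let $Y$ be as above, and let $U_1,\ldots,U_p\subseteq\Omega$ all have
  size $u$, where $1\leq u<n/16$. In time $\tO(nu^2+pu^3)$ we can find
  $w\in G$ such that $|U_i\cup U_i^w|\geq3u/2$ for at least half of the
  indices $i$.
\end{lemma}
\begin{proof}
  Put $d=|Y|$. For each $U=U_i$ separately, place $16d$ chips on each
  point of $U$. While some point $\beta$ has at least $2d$ chips,
  {\em fire}\/ it, by sending one chip to $\beta^y$ for each $y\in Y$.
  Let $\phi(\beta)$ count the firings of $\beta$ so far.

  A point which has fired always keeps at least $d$ chips. So at most
  $16u<n$ points ever fire, and every point is within $16u$ steps of one
  which has not fired. Suppose that $\phi(\beta)>\phi(\beta^y)$, and let
  $Z=\{\gamma:\phi(\gamma)\geq\phi(\beta)\}$. Since $Y$ is symmetric,
  the net number of chips that have left $Z$ is the sum of the drops in
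  $\phi$ along the steps leaving $Z$. These drops are positive, and
  there are only $16du$ chips. Hence $\phi(\beta)-\phi(\beta^y)\leq16du$,
  and it follows that $\phi\leq256du^2$ everywhere. So the game ends
  after $O(du^3)$ firings. Storing only nonzero values, in a balanced
  search tree, we can play it in time $\tO(u^3)$.

  Let $\phi_i$ be the final function for $U_i$. Every point ends with
  fewer than $2d$ chips, and so
  \begin{equation}\label{odometer}
    \frac1d\sum_{y\in Y}\bigl(\phi_i(\beta^y)-\phi_i(\beta)\bigr)
    \leq2-16\cdot1_{U_i}(\beta).
  \end{equation}
  Define $F(w)=\sum_i\sum_{\beta\in U_i}\phi_i(\beta^w)$, so that
  $0\leq F\leq256dpu^3$. Start with $w=1$. Whenever
  $\sum_i|U_i^w\cap U_i|>pu/4$, inequality (\ref{odometer}) shows that
  some $y\in Y$ has $F(wy)<F(w)-2pu$; replace $w$ by $wy$.
  There are at most $128du^2$ replacements, each costing $\tO(n+pu)$.
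  At the end $\sum_i|U_i^w\cap U_i|\leq pu/4$, so at least half of the
  terms are at most $u/2$.
\end{proof}

\begin{lemma}\label{transversal}
  A transversal of depth $O(\log^2n)$ can be constructed in time
  $\tO(n^{5/3}+n|S|)$.
\end{lemma}
\begin{proof}
  Put $a=n^{1/3}$. We maintain a symmetric list $X$ of elements of $G$,
  and measure distance in the graph on $\Omega$ that they define. We also
  maintain a set $Z$ of {\em centers}\/, numbers $u$ and $\rho$, and for
  each $z\in Z$ a set $U_z$ of $u$ points within distance $\rho$ of $z$.
  Every point of $\Omega$ will be within distance $\rho$ of a center.
  Initially $X=(1)$, $Z=\Omega$, $U_z=\{z\}$, $u=1$ and $\rho=0$.
  There are two operations.
  \begin{itemize}
  \item To {\em grow}\/, apply Lemma~\ref{chips} repeatedly to those sets
    $U_z$ which have not yet been enlarged, adding each $w^{\pm1}$ to
    $X$. When $|U_z\cup U_z^w|\geq3u/2$, replace $U_z$ by a subset of
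    this union of size $\lceil3u/2\rceil$. After $O(\log n)$ applications
    all the sets have been enlarged. Update $u$ and add one to $\rho$.
  \item To {\em thin}\/, keep only a maximal set of centers whose sets
    $U_z$ are disjoint. Then $|Z|\leq n/u$. Each discarded center is
    within $2\rho$ of a remaining one, so we triple $\rho$.
  \end{itemize}
  While $u<a$, we thin if $|Z|u^3>na^2$, and then in any case we grow.
  At the end we thin once more, so that $|Z|\leq n^{2/3}$. There are
  $O(\log n)$ growth operations. Each begins with $|Z|u^3\leq na^2$, and
  so takes time $\tO(n^{5/3})$. At the end $|X|=O(\log^2n)$.

  Suppose that two successive thinnings inside the loop occur at sizes
  $u_1$ and $u_2$. Then $(n/u_1)u_2^3>na^2$, which means that
  $\log(a/u_2)<\frac13\log(a/u_1)$. Once $u\geq a/2$, at most two
  iterations remain. So there are at most $\log_3\log n+O(1)$ thinnings,
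  and the final $\rho$ is $O(\log^2n)$.

  Breadth-first search from $Z$ divides $\Omega$ into trees rooted at the
  centers. For $\gamma$ in the tree of $z$, it gives a word $v_\gamma$ in
  $X$, of length at most $\rho$, carrying $z$ to $\gamma$. We compute and
  store, for each center $z$, a permutation $c_z\in G$ with
  $\alpha^{c_z}=z$. For the tree containing $\alpha$ take
  $c_z=v_\alpha^{-1}$. If $y\in Y$ carries a point $\gamma$ in the tree of
  $z$ into the tree of a center $z'$ not yet reached, take
  $c_{z'}=c_zv_\gamma yv_{\gamma^y}^{-1}$. By transitivity every center is
  reached, at a total cost of $\tO(n|Z|)$. The words $r_\gamma=c_zv_\gamma$
  form the required transversal.
\end{proof}

We fix this transversal from now on, and write
$$[\beta,\gamma]=\gamma^{r_\beta^{-1}}.$$
The pairs $(\beta,\gamma)$ and $(\alpha,[\beta,\gamma])$ lie in the same
$G$-orbit, and $[\beta,\gamma]$ can be computed in time $\tO(1)$.

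\subsection{Using small suborbits}
Our algorithm will come across suborbits which are small enough to be
computed completely. If it finds enough of them, it can either find a
block system or bound $|G|$. The proof adapts Babai's method of
distinguishing sets~\cite{Babai81}.

\begin{lemma}\label{small}
  Suppose that we know distinct suborbits $\Gamma_1,\ldots,\Gamma_\nu$,
  other than $\{\alpha\}$, of total size $\sigma\leq2n^{2/3}$. If
  $\nu\geq n^{1/3}$ or $\sigma\geq n^{2/3}$, then the block problem can be
  solved in time $\tO(n^{5/3}|S|)$.
\end{lemma}
\begin{proof}
  Put $\chi(\gamma,\beta)=i$ if $[\gamma,\beta]\in\Gamma_i$, and
  $\chi(\gamma,\beta)=0$ if there is no such $i$. This coloring of pairs
  is $G$-invariant. Say that $\gamma$ {\em distinguishes}\/ $\beta$ and
  $\beta'$ if $\chi(\gamma,\beta)\neq\chi(\gamma,\beta')$, and let
  $d(\beta,\beta')$ count such points $\gamma$. This function is
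  $G$-invariant and satisfies the triangle inequality.

  By transitivity and double counting, each set
  $J(\beta)=\{\gamma:\chi(\gamma,\beta)\neq0\}$ has size $\sigma$. In time
  $\tO(n\sigma)$ we can list the pairs of nonzero color, and so compute
  all the $d(\alpha,\beta)$. Choose $\lambda\neq\alpha$ minimizing
  $d_0=d(\alpha,\lambda)$, and compute $B(\lambda)$. If it is not $\Omega$
  we are done. Otherwise the directed graph with arc set
  $(\alpha,\lambda)^G$ is connected, since its components are blocks.
  We claim that then
  \begin{equation}\label{distinguish}
    d_0\geq\max\bigl(\nu,\sqrt{\sigma/3}\,\bigr).
  \end{equation}

  In-degrees and out-degrees in this graph are equal, so some arc leaves
  each $\Gamma_i$. An element of $G$ which maps that arc to
  $(\alpha,\lambda)$ maps $\alpha$ to a point $\gamma$ with
  $\chi(\gamma,\alpha)=i\neq\chi(\gamma,\lambda)$. Different $i$ give
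  different $\gamma$, so $d_0\geq\nu$.

  Now pass to the underlying undirected graph, of valency $v$ say. All
  points of $\Gamma_i$ have the same distance from $\alpha$. So each has a
  neighbor outside $\Gamma_i$ which is closer to $\alpha$. It follows
  that $\alpha$, and hence every point, distinguishes the ends of at least
  $\sigma$ edges. The ends of each of the $nv/2$ edges are distinguished
  by exactly $d_0$ points. Therefore $d_0v\geq2\sigma$.

  The ball of radius $3d_0$ about $\alpha$ has at least $2\sigma$ points.
  If the ball is $\Omega$, this holds because $n\geq64$. If not, it
  contains the disjoint neighborhoods of $d_0$ points spaced three apart
  on a shortest path from $\alpha$. Since
  $\sum_\beta|J(\alpha)\cap J(\beta)|=\sigma^2$, some $\beta$ in the ball
  has $|J(\alpha)\cap J(\beta)|\leq\sigma/2$. Then
  $\sigma\leq d(\alpha,\beta)\leq3d_0^2$, which completes the proof of
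  (\ref{distinguish}).

  Thus any two points are distinguished by at least
  $d_0\geq n^{1/3}/2$ points. By the union bound, a random list of
  $\lceil2(n/d_0)\ln n\rceil$ points distinguishes all pairs with positive
  probability. Only the identity of $G$ fixes every point of such a
  list. Hence $\log|G|=O(n^{2/3}\log^2n)$. We do not need to find the
  list.

  Finally, start with $H=1$ and apply Lemma~\ref{step} repeatedly. When
  it returns an element $h$, replace $H$ by $\langle H,h\rangle$ and
  extend the forest by edges labeled $h$. Each replacement at least
  doubles $|H|$. So the problem is solved after at most $\log|G|+1$
  applications, each taking time $\tO(n|S|)$.
\end{proof}

\subsection{Using large suborbits}
For $\lambda,\mu\neq\alpha$, write $\lambda\approx\mu$ if the
{\em unordered}\/ pairs $\{\alpha,\lambda\}$ and $\{\alpha,\mu\}$ lie in
the same $G$-orbit. In that case $B(\lambda)=B(\mu)$. For
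$\beta\neq\gamma$ and $g\in G$ we have
$$[\beta,\gamma]\approx[\gamma,\beta]\approx[\beta^g,\gamma^g].$$

We keep, in a union-find structure, a partition of
$\Omega\setminus\{\alpha\}$ into {\em cells}\/, each consisting of
equivalent points. Initially the cells are singletons. It suffices to
compute $B(\lambda)$ for one $\lambda$ in each cell, so we want to make
the cells large.

The idea is that if one side of a triangle has a large suborbit, then
so does one of the other two sides. A single expensive computation for
the first side can be reused for every choice of the third vertex.
This is analogous to Vishkin's duels in string matching~\cite{Vishkin}.

\begin{lemma}\label{duel}
  Let $\beta\neq\gamma$, let $s$ be a positive integer, and let $\Gamma$
  be the suborbit containing $[\beta,\gamma]$. In time
  $\tO(n|S|\min(s^2,|\Gamma|))$ we reach one of two outcomes.
  \begin{enumerate}
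  \item We compute $\Gamma$, and $|\Gamma|<s^2$.
  \item We merge cells so that, for every $\omega\neq\beta,\gamma$, at
    least one of $[\beta,\omega]$ and $[\gamma,\omega]$ lies in a cell of
    size at least $s$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  By Schreier's lemma, $G_\alpha$ is generated by the $n|S|$ words
  $r_\omega yr_{\omega^y}^{-1}$, for $\omega\in\Omega$ and $y\in S$. Use
  them to enumerate the orbit of $\delta=[\beta,\gamma]$. For each point
  found, store a permutation in $G_\alpha$ carrying $\delta$ to it.
  This costs $\tO(n|S|)$ per point. Stop when $s^2$ points have been
  found. If the orbit is exhausted first, we have the first outcome.

  Otherwise, conjugating by $r_\beta$ gives elements
  $f_1,\ldots,f_{s^2}\in G_\beta$ for which the points $\gamma^{f_i}$ are
  distinct. For each $\omega\neq\beta,\gamma$, compute the images
  $\omega^{f_i}$. If at least $s$ of them are distinct, then the points
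  $[\beta,\omega^{f_i}]$ include $s$ distinct points equivalent to
  $[\beta,\omega]$. If not, some point $\omega'$ equals $\omega^{f_i}$ for
  at least $s$ indices $i$. For these indices the points
  $[\omega',\gamma^{f_i}]$ are distinct, and are equivalent to
  $[\gamma,\omega]$. In either case we merge the cells of the equivalent
  points just found. This costs $\tO(s^2)$ for each $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deterministic}]
  Construct the transversal of Lemma~\ref{transversal}. Besides the
  cells, we keep the suborbits $\Gamma_1,\ldots,\Gamma_\nu$ returned so far
  by Lemma~\ref{duel}, and their total size $\sigma$. Each of them will
  have fewer than $n^{2/3}$ points. As soon as $\nu\geq n^{1/3}$ or
  $\sigma\geq n^{2/3}$, we finish by Lemma~\ref{small}.

  There is a phase for each $s=2,4,8,\ldots$ with $s\leq n^{1/3}$.
  In phase $s$, let $C$ denote the current set of points in cells of
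  size less than $s$. While $|C|>3sn^{2/3}$, we perform the following
  round.
  \begin{enumerate}
  \item Put $k=\lceil2n/|C|\rceil$, so that $k\leq3n/|C|<n^{1/3}/2$.
    Greedily choose distinct points $\gamma_1,\ldots,\gamma_k$ such that
    no $[\gamma_i,\gamma_j]$ with $i<j$ lies in a recorded suborbit.
    Each choice rules out at most $\sigma+1\leq2n^{2/3}$ points, so this
    is possible.
  \item Put $C_i=C^{r_{\gamma_i}}=\{\omega:[\gamma_i,\omega]\in C\}$, and
    find $i<j$ maximizing $|C_i\cap C_j|$.
  \item Apply Lemma~\ref{duel} to $\gamma_i$, $\gamma_j$ and $s$.
  \end{enumerate}
  The first two steps take time $\tO(nk)=\tO(n^{4/3})$, since there are
  fewer than $k^2$ intersections to count and $k|C|\leq3n$.

  A round with the first outcome of Lemma~\ref{duel} records a new
  suborbit. Over all phases there are at most $n^{1/3}+1$ such rounds,
  and their suborbits have total size at most $2n^{2/3}$. Their total
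  cost is therefore $\tO(n^{5/3}|S|)$.

  Consider a round with the second outcome. By Cauchy--Schwarz,
  $$\sum_{i,j=1}^k|C_i\cap C_j|\geq(k|C|)^2/n\geq2k|C|.$$
  The diagonal terms contribute $k|C|$, so the chosen pair has
  $$|C_i\cap C_j|\geq|C|/k\geq|C|^2/(3n).$$
  For each $\omega$ in this intersection, one of $[\gamma_i,\omega]$ and
  $[\gamma_j,\omega]$ leaves $C$. Each of these is an injective function
  of $\omega$, so $C$ loses at least $|C|^2/(6n)$ points. Unless $C$
  becomes empty, $n/|C|$ therefore increases by at least $1/6$. So phase
  $s$ has $O(n^{1/3}/s)$ such rounds, each costing
  $\tO(n^{4/3}+n|S|s^2)$. As $s\leq n^{1/3}$, the total over all phases is
  again $\tO(n^{5/3}|S|)$.

  Suppose that all the phases are completed. Cells only grow, so for each
  $s$ there are still at most $3sn^{2/3}$ points in cells of size less
  than $s$. Hence at most $6n^{2/3}$ cells have size in $[s/2,s)$. The
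  cells in none of these ranges have size greater than $n^{1/3}/2$, and
  so number at most $2n^{2/3}$. There are thus $O(n^{2/3}\log n)$ cells.
  We compute $B(\lambda)$ for one $\lambda$ in each, in total time
  $\tO(n^{5/3}|S|)$. Either one of these blocks gives a block system, or
  $G$ is primitive.
\end{proof}

Whether the block problem has a deterministic nearly linear time
algorithm for all transitive groups remains open. By Lemma~\ref{step},
a deterministic version of Lemma~\ref{suborbits} would give one.

\end{document}
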